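\documentclass[oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\large\bfseries Local Limit Theorem for the Self-Avoiding Walk\\ in Five or More Dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

We find the pointwise asymptotics of the number of $n$-step nearest-neighbour self-avoiding walks from $0$ to $x$ in $\Z^d$, for every $d\geq5$. The leading term is a Gaussian density multiplied by the probability that two independent infinite self-avoiding walks, started at $0$ and at $x$, never meet. The remainder obeys a Gaussian bound with a polynomial gain in $n$. We also show that the number of self-avoiding polygons of even length $n$ is asymptotic to $(d/2\pi D)^{d/2}\mu^nn^{-1-d/2}$, where $\mu$ is the connective constant and $D$ is the diffusion constant, and that a long random polygon converges to the Brownian bridge.

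\bigskip

The Euclidean norm is written $|\cdot|$. For $x\in\Z^d$ and $n\in\Z$, we write $x\equiv n$ when $x_1+\dots+x_d-n$ is even. For functions on $\Z^d$, the symbols $\|f\|_q$ and $f*g$ denote the $\ell^q$ norm and the convolution, and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. We set
$$\bpi:=(\pi,\dots,\pi),\qquad \Omega:=\Big\{k\in[-\pi,\pi]^d:\ \textstyle\sum_i|k_i|\leq d\pi/2\Big\}.$$
The set $\Omega$ is a fundamental domain for the shift $k\mapsto k+\bpi$ of the torus. If $f$ is supported on $\{x\equiv n\}$, then $\hat f(k+\bpi)=(-1)^n\hat f(k)$, so that $\|f\|_2^2=2(2\pi)^{-d}\int_\Omega|\hat f|^2$.

All paths take nearest-neighbour steps. The positive constants $C$ and $c$, and those implied by $\lesssim$ and $O(\cdot)$, may change at each occurrence. They depend only on $d$ unless we say otherwise.

\section{Introduction and main result}

\subsection{Context}

Let $c_n(x)$ be the number of $n$-step self-avoiding walks from $0$ to $x$ in $\Z^d$. Let $c_n=\sum_xc_n(x)$ and $\mu=\lim c_n^{1/n}$, and let $q_n$ be the number of self-avoiding polygons with $n$ edges, counted up to translation. A classical prediction \cite[Sections 1.4 and 2.1]{MS} is that, for fixed $x\neq0$ and along integers $n$ of the appropriate parity,
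\begin{equation}\label{conj}
c_n(x)\sim\mathrm{const}(x)\,\mu^nn^{\alpha_{\rm sing}-2},\qquad q_n\sim\mathrm{const}\;\mu^nn^{\alpha_{\rm sing}-3}.
\end{equation}
The exponent is expected to satisfy the hyperscaling relation, which reads $2-\alpha_{\rm sing}=d/2$ for $d\geq5$.

In these dimensions, Hara and Slade \cite{HS1,HS2} used the lace expansion of Brydges and Spencer \cite{BS} to obtain the asymptotics of $c_n$ and the convergence of the walk to Brownian motion. These results involve a sum over the endpoint and do not give \eqref{conj}. To our knowledge, \eqref{conj} has not been established in any dimension $d\geq2$. We prove it for all $d\geq5$, as part of a local limit theorem that is uniform in $x$.

The lace expansion turns $c_n(x)$ into the solution of a convolution recursion whose kernel changes sign. This places the problem next to the theory of convolution powers of complex sequences \cite{RS,CF,Coe,ARV}. We borrow our strategy from Coeuret's local limit theorem \cite{Coe}, which builds on \cite{CF}. There, the temporal Green's function is written as the inverse Laplace transform of the spatial one. The leading mode is isolated near the points where the spectrum touches the unit circle, and the contour is pushed into the region where the spatial Green's function has been continued holomorphically. The outcome is an explicit leading term with a Gaussian remainder.

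Our kernel has a polynomial tail in time, so this continuation is not available. We recover it by truncating the kernel at a time that depends on $n$. The truncation error is then small only in $\ell^2$. This loss is genuine: the pure Gaussian approximation fails pointwise, since $c_n(0)=0$. We pass from $\ell^2$ to pointwise asymptotics by gluing two walks whose ends are prescribed, and the gluing produces the missing factor.

\subsection{Hypotheses and known results}

Our only hypothesis is $d\geq5$. We set
$$a_n(x):=\mu^{-n}c_n(x),\qquad G(x):=\sum_{n\geq0}a_n(x),\qquad B:=\sum_{x\neq0}G(x)^2 .$$
These functions are even in $x$, and cutting a walk in two gives $a_{n+m}\leq a_n*a_m$. Besides the algebra of the lace expansion, we rely on two published theorems.

\begin{known}[Hara and Slade \cite{HS1,HS2}, Hara \cite{Hara}]\label{thA}
Let $d\geq5$.
\begin{enumerate}
\item[(i)] There are $A,D>0$ such that $c_n\sim A\mu^n$ and $c_n^{-1}\sum_x|x|^2c_n(x)\sim Dn$.
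\item[(ii)] We have $B(1+B)<1$.
\item[(iii)] For every $\gamma<(d-2)/2$, we have $\sup_x\sum_nn^\gamma a_n(x)<\infty$.
\item[(iv)] We have $0\leq\hat G(k)\leq C|k|^{-2}$ on $[-\pi,\pi]^d$, and $G(x)\leq C(1+|x|)^{2-d}$.
\end{enumerate}
\end{known}

Statements (i), (iii) and the bound on $\hat G$ are among the main results of \cite{HS1}; see also \cite[Section 6.1]{MS}. Statement (ii) is the bubble bound \cite[Theorem 2.5]{HS1}, whose proof in \cite{HS2} is computer assisted. The decay of $G$ is from \cite{Hara}. We need no further numerical estimate. We write $\bar A:=\sup_n\|a_n\|_1$, which is finite by (i).

\begin{known}[Kesten \cite{Kes}; see {\cite[Theorem 7.2.3]{MS}}]\label{thB}
Let $P$ be a self-avoiding path in the cube $\{0,1,2,3\}^d$ whose endpoints are corners of the cube. Say that $P$ occurs at $v$ in $\omega$ if $\omega$ traverses $v+P$ in consecutive steps and visits no other point of $v+\{0,1,2,3\}^d$. There are $\alpha,c,C>0$ such that at most $C\mu^ne^{-cn}$ self-avoiding walks of length $n$ starting at $0$ have fewer than $\alpha n$ occurrences of $P$.
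\end{known}

For a finite path $\xi$ starting at $0$, the proportion of $n$-step self-avoiding walks that begin with $\xi$ has a limit $\nu(\xi)$ as $n\to\infty$ \cite{Law,HS1}. This fact also drops out of Section~\ref{step2}. The limits define the law $\nu$ of the \emph{infinite self-avoiding walk}. With $\omega^1,\omega^2$ independent and of law $\nu$, we define
\begin{align*}
Q(x)&:=\mathbb{P}\big(\omega^1(i)\neq x+\omega^2(j)\text{ for all }i,j\geq0\big),\\
Q_*&:=\mathbb{P}\big(\omega^1(i)\neq\omega^2(j)\text{ for all }(i,j)\neq(0,0)\big).
\end{align*}

\subsection{Main results and comparison to previous results}

The Gaussian density adapted to the parity of the lattice is
$$H_n(x):=2\,\one_{x\equiv n}\Big(\frac{d}{2\pi Dn}\Big)^{d/2}\exp\Big(-\frac{d|x|^2}{2Dn}\Big).$$

\begin{theorem}\label{th1}
Let $d\geq5$ and $0<\eta<1/20$. There are $C,c>0$, depending on $d$ and $\eta$, such that
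\begin{equation}\label{main}
\forall n\geq1,\ \forall x\in\Z^d,\qquad\Big|\frac{c_n(x)}{\mu^n}-A\,Q(x)H_n(x)\Big|\leq\frac{C}{n^{d/2+\eta}}\exp\Big(-c\frac{|x|^2}{n}\Big).
\end{equation}
Moreover $Q(0)=0$, and for $x\neq0$ we have $Q(x)>0$ and $1-Q(x)\lesssim|x|^{4-d}$. When $|x|=1$, we have $Q(x)=\mu/(2dA)$.
\end{theorem}

For fixed $x\neq0$ and $n\equiv x$, Theorem~\ref{th1} gives
$$c_n(x)\sim2A\,Q(x)\Big(\frac{d}{2\pi D}\Big)^{d/2}\mu^nn^{-d/2},$$
which is the first half of \eqref{conj} with $\alpha_{\rm sing}=2-d/2$. It also gives the bound $c_n(x)\lesssim\mu^nn^{-d/2}e^{-c|x|^2/n}$, and the ordinary local central limit theorem when $|x|\to\infty$ with $|x|=O(\sqrt n)$. We have not tried to optimize the exponent $1/20$. The closest earlier results are the following.

\medskip
$\bullet$ For all $d\geq5$, the available information on $c_n(x)$ is Theorem~\ref{thA}(iii). It is an upper bound, summed over $n$, and it misses the predicted exponent by an arbitrarily small amount.

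\medskip
$\bullet$ The bound $\sup_xc_n(x)\lesssim\mu^nn^{-d/2}$ is proved in \cite[Theorem 6.1.3]{MS} for sufficiently large $d$, and for sufficiently spread-out walks when $d>4$. The inductive method \cite{HHS,HoS} yields local central limit theorems for weakly self-avoiding and spread-out walks. For the latter, the endpoint is averaged over a growing box. These results need a small parameter and give no lower bound at a fixed site.

\medskip
$\bullet$ Pointwise approximations with Gaussian error terms are obtained for weakly self-avoiding walks with small interaction in \cite{BR}, and in continuous space in \cite{ABR}. Near the origin their error has the same order as the main term. Theorem~\ref{th1} identifies the correction there, and it applies to the strictly self-avoiding walk.

\medskip
$\bullet$ In every dimension $d\geq2$, the probability that an $n$-step walk ends next to its starting point is at most $n^{-1/4+o(1)}$ \cite{DGHM}; see \cite{Ham} for related bounds on $q_n$. For $d\geq5$ and odd $n$, Theorem~\ref{th1} shows that this probability is asymptotic to $(2\mu/A)(d/2\pi Dn)^{d/2}$.

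\medskip
Several of our tools are classical in this subject. Cutting off the memory to gain analyticity goes back to \cite{BS,Sl87} and is used for $c_n(x)$ in \cite[Chapter 6]{MS}. The block decomposition of Section~\ref{step2} is the one behind the construction of $\nu$ in \cite{Law,HS1}. Exchanging two local patterns is Kesten's device \cite{Kes}. Constant factors attached to junctions of mutually avoiding walks appear, for spread-out models, in \cite{HoS2,HJSS}.

\subsection{Extending the result to closed walks}

Call a path of length $n\geq4$ a \emph{closed self-avoiding walk} if $\omega(0)=\omega(n)=0$ and $\omega(0),\dots,\omega(n-1)$ are distinct. There are $2nq_n$ of them.

\begin{theorem}\label{th2}
Let $d\geq5$. As $n\to\infty$ through even integers,
$$q_n=\Big(\frac{d}{2\pi D}\Big)^{d/2}\frac{\mu^n}{n^{1+d/2}}\Big(1+O\big(n^{-1/20}\big)\Big).$$
If $\omega$ is a uniformly chosen closed self-avoiding walk of length $n$, interpolated linearly, then $\big(\omega(nt)/\sqrt{Dn/d}\big)_{0\leq t\leq1}$ converges in law in $C([0,1],\R^d)$ to the standard Brownian bridge.
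\end{theorem}

\subsection{Plan of the paper}

Section~\ref{spatial} describes the Laplace transform in time of $a_n$. Section~\ref{temporal} inverts this transform and proves a uniform approximation of $a_n$ in three steps. Section~\ref{closing} deduces \eqref{main} and Theorem~\ref{th2}. Section~\ref{compQ} establishes the remaining properties of $Q$. Two auxiliary lemmas are proved in the Appendix (Section~\ref{app}).

\section{Spatial Green's function}\label{spatial}

We first recall the lace expansion \cite{BS}, \cite[Chapter 3]{Sl06}. Given a path $\omega$, let $U_{ij}:=-\one_{\omega(i)=\omega(j)}$ and
$$K[s,t]:=\prod_{s\leq i<j\leq t}(1+U_{ij}).$$
Thus $K[s,t]$ is the indicator that $\omega$ is self-avoiding on $[s,t]$. A set of pairs $i<j$ in $[s,t]$ is a \emph{connected graph} if the open intervals $(i,j)$ cover $(s,t)$. For $t-s\geq2$, let $J[s,t]$ be the sum over connected graphs of $\prod U_{ij}$. We put $J[s,s+1]:=1$. These weights are invariant under translations, lattice symmetries and time reversal.

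Expanding $K[s,t]$ and isolating the component of $s$ gives $K[s,t]=\sum_{s<m\leq t}J[s,m]K[m,t]$ for $s<t$. By iteration, every path satisfies
\begin{equation}\label{blocks}
K[s,t]=\sum_{l\geq1}\ \sum_{s=t_0<t_1<\dots<t_l=t}\ \prod_{i=1}^lJ[t_{i-1},t_i].
\end{equation}
Summing over the $m$-step paths from $0$ to $x$, we define
$$J_m(x):=\mu^{-m}\sum_\omega J[0,m],\qquad\bar J_m(x):=\mu^{-m}\sum_\omega\big|J[0,m]\big|,\qquad j_m:=\|\bar J_m\|_1 .$$
Then $a_n=\sum_{m=1}^nJ_m*a_{n-m}$ for $n\geq1$. From now on we fix
$$\gamma:=\frac d4+\frac15,\qquad\text{so that}\qquad\frac75<\gamma<\frac{d-2}2 .$$

\begin{lemma}\label{moments}
We have $\sum_{m,x}(m^\gamma+|x|^3)\bar J_m(x)<\infty$. In particular, $\sum_{m>M}j_m\lesssim M^{-\gamma}$.
\end{lemma}

This is a standard diagrammatic estimate, and the Appendix contains its proof. For $\Re\tau\geq0$, let
$$F(\tau,k):=1-\sum_{m\geq1}e^{-m\tau}\hat J_m(k).$$
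By Lemma~\ref{moments}, $F$ and $\partial_\tau F$ are continuous up to the imaginary axis. They are $2\pi i$-periodic in $\tau$, and $F(\tau+i\pi,k+\bpi)=F(\tau,k)$. The \emph{spatial Green's function} is $\sum_ne^{-n\tau}a_n(x)$. The recursion for $a_n$ identifies its Fourier transform:
\begin{equation}\label{resolvent}
\forall\,\Re\tau>0,\qquad\sum_{n\geq0}e^{-n\tau}\hat a_n(k)=\frac1{F(\tau,k)}.
\end{equation}
The next two lemmas show that $(0,0)$ and its image $(i\pi,\bpi)$ are the only zeros of $F$ up to periodicity. They play the role of the tangency points of \cite{Coe}.

\begin{lemma}[Far from the tangency points]\label{aperiodic}
If $\theta\in\R\setminus\pi\Z$, then $F(i\theta,k)\neq0$ for every $k$.
\end{lemma}

The proof uses Theorem~\ref{thB} and is given in the Appendix.

\begin{lemma}[Close to the tangency points]\label{symbol}
There is $\kappa>0$ such that, for $k\in\Omega$, $0\leq\Re\tau\leq1$ and $|\Im\tau|\leq\pi$, and with $\rho:=|\tau|+|k|^2$,
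\begin{equation}\label{expF}
\partial_\tau F(\tau,k)=\frac1A+O(\rho^{1/5}),\qquad F(\tau,k)=\frac{\tau+\kappa|k|^2}{A}+O(\rho^{6/5}),
\end{equation}
and
\begin{equation}\label{lowF}
|F(\tau,k)|\geq c\rho .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{resolvent} and Theorem~\ref{thA}(i), $F(\sigma,0)\sim\sigma/A$ as $\sigma\downarrow0$. Hence $F(0,0)=0$ and $\partial_\tau F(0,0)=1/A$. On the support of $J_m$ we have $|x|\leq m$, and therefore
$$|e^{-m\tau+ik\cdot x}-1|\leq\min\big(2,\,m|\tau|+m|k|\big)\lesssim m^{2/5}\rho^{1/5}.$$
Since $\sum m^{7/5}j_m<\infty$, the first estimate in \eqref{expF} follows.

The third spatial moment in Lemma~\ref{moments} and the lattice symmetries give $F(0,k)=\kappa|k|^2/A+O(|k|^3)$ for some real $\kappa$. Integrating $\partial_\tau F$ along $[0,\tau]$ gives the second estimate in \eqref{expF}.

Summing the recursion over $n$ shows that $F(0,k)\hat G(k)=1$ almost everywhere. By Theorem~\ref{thA}(iv) and continuity, $F(0,k)\geq c|k|^2$ on $[-\pi,\pi]^d$. Thus $\kappa>0$. As $\Re\tau\geq0$, we get $|\tau+\kappa|k|^2|\geq c\rho$, which proves \eqref{lowF} for small $\rho$.

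By compactness, it remains to check that $F$ has no zero with $\rho>0$ in the stated region. For $\Re\tau>0$ this follows from \eqref{resolvent}. For $\tau=0$ it was just shown. For $\tau=\pm i\pi$ we have $F(\tau,k)=F(0,k+\bpi)$, which is nonzero because $k+\bpi\notin2\pi\Z^d$ for $k\in\Omega$. Lemma~\ref{aperiodic} covers the other imaginary values of $\tau$.
\end{proof}

\section{Temporal Green's function}\label{temporal}

\subsection{Estimates far from the axis $x=0$}

We start with a Gaussian bound on the tail of $a_n$. It uses only Theorem~\ref{thA}(i) and submultiplicativity.

\begin{lemma}\label{tail}
For $n\geq1$ and $r\geq0$, we have $\sum_{|x|\geq r}a_n(x)\leq Ce^{-cr^2/n}$.
\end{lemma}

\begin{proof}
For $\lambda\geq0$, let $M_n(\lambda):=\sum_xa_n(x)e^{\lambda x_1}$. Then $M_{n+m}\leq M_nM_m$. We claim that, for $\varepsilon_0>0$ small enough,
\begin{equation}\label{induc}
n\lambda^2\leq\varepsilon_0\quad\Longrightarrow\quad M_n(\lambda)\leq2\bar A.
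\end{equation}
We argue by induction on $n$. The case $n=0$ is trivial, and for $1\leq n<8$ we have $M_n(\lambda)\leq\bar Ae^{8\sqrt{\varepsilon_0}}$. For $n\geq8$, write $n$ as a sum of eight integers, each at most $n/4$. The induction hypothesis applies to each of them with the parameter $2\lambda$, so $M_n(2\lambda)\leq(2\bar A)^8$. Using $e^t-1\leq|t|e^t$ and the Cauchy--Schwarz inequality,
$$M_n(\lambda)-M_n(0)\leq\lambda\Big(\sum_x|x|^2a_n(x)\Big)^{1/2}M_n(2\lambda)^{1/2}\leq C\sqrt{\varepsilon_0}\,(2\bar A)^4 .$$
Here $C$ depends only on Theorem~\ref{thA}(i). The right-hand side is at most $\bar A$ when $\varepsilon_0$ is small, which proves \eqref{induc}.

For $0<\lambda^2\leq\varepsilon_0$ and arbitrary $n$, cut $n$ into pieces of length $\lfloor\varepsilon_0/\lambda^2\rfloor$ and a shorter remainder. This gives $M_n(\lambda)\leq Ce^{Cn\lambda^2}$. For $r\leq n$, the choice $\lambda=cr/n$ with $c$ small yields $\sum_{x_1\geq r}a_n(x)\leq Ce^{-cr^2/n}$. For $r>n$ this sum is zero. The lemma follows by symmetry.
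\end{proof}

\subsection{Plan of the proof close to the axis $x=0$}

Let $p_n:=2nq_n\mu^{-n}$ be the normalized number of closed self-avoiding walks. The rest of this section proves the following uniform estimate.

\begin{lemma}\label{uniform}
We have
$$\sup_x\big|a_n(x)-A^2Q_*\,Q(x)H_n(x)\big|\lesssim n^{-d/2-1/20}$$
and, for even $n\geq4$,
$$\big|p_n-A^2Q_*^2\,H_n(0)\big|\lesssim n^{-d/2-1/20}.$$
\end{lemma}

$\bullet$ \textbf{Step 1.} We invert \eqref{resolvent} and obtain a local limit theorem in $\ell^2$.

\begin{lemma}\label{L2}
We have $\|a_n-AH_n\|_2\lesssim n^{-d/4-1/10}$.
\end{lemma}

$\bullet$ \textbf{Step 2.} We show that the two ends of the walk are asymptotically independent of each other and of the displacement. For $T$-step paths $\xi,\xi'$ starting at $0$, let $a_n^{\xi,\xi'}(x)$ be $\mu^{-n}$ times the number of $n$-step self-avoiding walks such that
$$\omega(i)=\xi(i)\quad\text{and}\quad\omega(n-i)=x+\xi'(i)\qquad\text{for }0\leq i\leq T.$$

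\begin{lemma}\label{ends}
For $n$ large enough and $1\leq T\leq n^{1/10}$,
$$\sum_{\xi,\xi'}\big\|a_n^{\xi,\xi'}-A\,\nu(\xi)\nu(\xi')H_n\big\|_2\lesssim n^{-d/4-1/10},$$
with a constant independent of $T$.
\end{lemma}

$\bullet$ \textbf{Step 3.} We glue two walks of length about $n/2$. A convolution of two $\ell^2$ approximations is a uniform approximation, and this gives Lemma~\ref{uniform}.

\subsection{Step 1: From the spatial to the temporal Green's function}

\paragraph{The leading mode.} Let $k\in\Omega$. Differentiating \eqref{resolvent} in $\tau$ and inverting gives
$$n\,\hat a_n(k)=\frac1{2\pi i}\int_{1/n-i\pi}^{1/n+i\pi}e^{n\tau}\frac{\partial_\tau F(\tau,k)}{F(\tau,k)^2}\,d\tau .$$
The leading mode in \eqref{expF} satisfies
$$nAe^{-n\kappa|k|^2}=\frac1{2\pi i}\int_{1/n-i\infty}^{1/n+i\infty}e^{n\tau}\frac{A}{(\tau+\kappa|k|^2)^2}\,d\tau .$$
The part $|\Im\tau|>\pi$ of the second integral is $O(1)$. For $|\Im\tau|\leq\pi$, Lemma~\ref{symbol} shows that the two integrands differ by $O(\rho^{-9/5})$, hence by $O(|\tau|^{-9/5})$. The integral of this bound is $O(n^{4/5})$. Therefore
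\begin{equation}\label{lowfreq}
\forall k\in\Omega,\qquad\big|\hat a_n(k)-Ae^{-n\kappa|k|^2}\big|\lesssim n^{-1/5}.
\end{equation}
In particular, the endpoint divided by $\sqrt n$ converges in law to a centred Gaussian vector of covariance $2\kappa I$. Second moments converge by Lemma~\ref{tail}, so $\kappa=D/(2d)$.

The Poisson summation formula now gives
\begin{equation}\label{poisson}
\forall k\in\Omega,\qquad\hat H_n(k)=e^{-n\kappa|k|^2}+O(e^{-cn}).
\end{equation}
We record its consequences for later use. We have $\|H_n\|_1\to1$ and $\|H_n\|_2\lesssim n^{-d/4}$, and
\begin{align}
\|H_{n_1}*H_{n_2}-H_n\|_\infty&\lesssim e^{-cn}&&\text{if }n_1+n_2=n\text{ and }n_1,n_2\geq n/3,\label{semigroup}\\
\|H_{n-m}(\cdot-y)-H_n\|_2&\lesssim m\,n^{-d/4-1/2}&&\text{if }1\leq m\leq n/2,\ |y|\leq m\text{ and }y\equiv m.\label{shift}
\end{align}
For \eqref{shift}, note that the difference of the Fourier transforms is $O(m|k|e^{-n\kappa|k|^2/2}+e^{-cn})$ on $\Omega$.

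\paragraph{Crossing the imaginary axis.} Let $\varepsilon:=1/(5d)$ and $M:=\lfloor n^{1-\varepsilon}\rfloor$. We now take $k\in\Omega$ with $|k|^2\geq n^{2\varepsilon-1}$, so that $M|k|^2\geq n^\varepsilon/2$. The truncated symbol
$$F_M(\tau,k):=1-\sum_{m\leq M}e^{-m\tau}\hat J_m(k)$$
is entire in $\tau$. For $-1/M\leq\sigma\leq0$ and $|\theta|\leq\pi$,
$$|F_M(\sigma+i\theta,k)-F(i\theta,k)|\leq\sum_{m\leq M}\frac{Cm}M\,j_m+\sum_{m>M}j_m\lesssim\frac1M .$$
For large $n$ this is much smaller than $|k|^2$. By \eqref{lowF}, we then have
\begin{equation}\label{lowFM}
|F_M(\sigma+i\theta,k)|\geq c\,(|\theta|+|k|^2)\qquad\text{for }-1/M\leq\sigma\leq0,\ |\theta|\leq\pi .
\end{equation}
Since $k\neq0$, the inversion of \eqref{resolvent} may be carried out on the imaginary axis. We write $1/F=1/F_M+(1/F-1/F_M)$ there. By \eqref{lowFM} and periodicity, the contour for the first term can be moved to $\Re\tau=-1/M$:
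$$\hat a_n(k)=\frac1{2\pi i}\int_{-1/M-i\pi}^{-1/M+i\pi}\frac{e^{n\tau}}{F_M(\tau,k)}\,d\tau+\frac1{2\pi i}\int_{-i\pi}^{i\pi}e^{n\tau}\,\frac{F_M-F}{F\,F_M}(\tau,k)\,d\tau .$$
The first term is $O(e^{-n^\varepsilon}|k|^{-2})$. In the second term, $|F_M-F|\lesssim M^{-\gamma}$ and $\int(|\theta|+|k|^2)^{-2}d\theta\lesssim|k|^{-2}$. Since $\gamma(1-\varepsilon)\geq d/4+1/10$, we obtain
\begin{equation}\label{highfreq}
|\hat a_n(k)|\lesssim n^{-d/4-1/10}\,|k|^{-2}\qquad\text{for }k\in\Omega,\ |k|^2\geq n^{2\varepsilon-1}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L2}]
We may assume that $n$ is large, and we estimate $\hat a_n-A\hat H_n$ in $L^2(\Omega)$. On $\{|k|^2\leq n^{2\varepsilon-1}\}$, the estimates \eqref{lowfreq} and \eqref{poisson} give a contribution
$$O\big(n^{-1/5}\,n^{(2\varepsilon-1)d/4}\big)=O\big(n^{-d/4-1/10}\big).$$
On the complement, $\hat H_n=O(e^{-cn^{2\varepsilon}})$. There we apply \eqref{highfreq}, noting that $|k|^{-2}$ belongs to $L^2(\Omega)$ because $d\geq5$.
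\end{proof}

\paragraph{Pointwise upper bounds.} Let $n\geq2$, $n_1:=\lfloor n/2\rfloor$ and $n_2:=n-n_1$. Lemma~\ref{L2} gives
$$\|a_n\|_\infty\leq\|a_{n_1}\|_2\,\|a_{n_2}\|_2\lesssim n^{-d/2}.$$
In the sum $\sum_ya_{n_1}(y)a_{n_2}(x-y)$, one of $|y|$ and $|x-y|$ is at least $|x|/2$. We apply Lemma~\ref{tail} to the corresponding factor and the supremum bound to the other one. This gives, for all $n\geq1$,
\begin{equation}\label{gauss}
a_n(x)\lesssim n^{-d/2}e^{-c|x|^2/n}.
\end{equation}
Estimating the longest factor in $\ell^\infty$ and the others in $\ell^1$, we also get, for each fixed $r$,
\begin{equation}\label{loop}
\|a_{m_1}*\dots*a_{m_r}\|_\infty\leq C_r\,(1+m_1+\dots+m_r)^{-d/2}.
\end{equation}

\subsection{Step 2: Proof of Lemma \ref{ends}}\label{step2}

For $m\geq T$, set
$$L[0,m]:=\sum_{0\leq s<T}K[0,s]\,J[s,m].$$
This is the part of the sum \eqref{blocks} on $[0,m]$ in which $m$ is the first $t_i$ that is at least $T$. Let $\ell_m^\xi(y)$ be $\mu^{-m}$ times the sum of $L[0,m]$ over the $m$-step paths from $0$ to $y$ that begin with $\xi$. Then
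$$w_m:=\sum_\xi\|\ell^\xi_m\|_1\leq\bar A\sum_{0\leq s<T}j_{m-s}.$$
A given value $p$ of $m-s$ arises from at most $\min(p,T)$ pairs $(s,m)$ with $0\leq s<T\leq m$, and then $m<T+p$. Lemma~\ref{moments} therefore gives, uniformly for $T\leq n/8$,
\begin{equation}\label{w}
\sum_mw_m\lesssim1,\qquad\sum_mm\,w_m\lesssim T,\qquad\sum_{m>n/4}w_m\lesssim Tn^{-\gamma}.
\end{equation}

By \eqref{blocks}, $K[0,n]=\sum_{m=T}^nL[0,m]K[m,n]$. Hence the number of $n$-step self-avoiding walks beginning with $\xi$ equals $\mu^n\sum_{m=T}^n\hat\ell^\xi_m(0)\,\|a_{n-m}\|_1$. Dividing by $c_n$ and using dominated convergence, we find
\begin{equation}\label{nu}
\nu(\xi)=\sum_{m\geq T}\sum_y\ell_m^\xi(y).
\end{equation}

We next split \eqref{blocks} on $[0,n]$ according to whether some $t_i$ lies in $[T,n-T]$. If so, let $m$ be the first such $t_i$ and let $n-m'$ be the last. If not, a single factor $J[s,n-s']$ with $s,s'<T$ covers this interval. Summing over the paths with ends $\xi,\xi'$, and using time reversal on $[n-m',n]$, we obtain
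\begin{equation}\label{twosided}
a_n^{\xi,\xi'}(x)=\sum_{\substack{m,m'\geq T\\ m+m'\leq n}}\ \sum_{y,y'}\ell^\xi_m(y)\,\ell^{\xi'}_{m'}(y')\,a_{n-m-m'}(x-y+y')+R^{\xi,\xi'}(x),
\end{equation}
where
$$\sum_{\xi,\xi'}\|R^{\xi,\xi'}\|_1\leq\bar A^2\sum_{0\leq s,s'<T}j_{n-s-s'}\lesssim Tn^{-\gamma}.$$

We transform the right-hand side of \eqref{twosided} in four stages. Each error is measured in $\ell^2$ and summed over $\xi,\xi'$, using \eqref{w}.
\begin{itemize}
\item Discard $R^{\xi,\xi'}$ and the terms with $\max(m,m')>n/4$. Since $\|a_t\|_2\leq\bar A$ for all $t$, the error is $O(Tn^{-\gamma})$.
\item In the remaining terms $n-m-m'\geq n/2$. Replace $a_{n-m-m'}$ by $AH_{n-m-m'}$. By Lemma~\ref{L2}, the error is $O(n^{-d/4-1/10})$.
\item Replace $H_{n-m-m'}(\cdot-y+y')$ by $H_n$. We have $|y-y'|\leq m+m'$ and $y-y'\equiv m+m'$, so by \eqref{shift} the error is $O(Tn^{-d/4-1/2})$.
\item Extend the sums to all $m,m'\geq T$. The error is $O(Tn^{-\gamma})$.
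\end{itemize}
By \eqref{nu}, what remains is $A\nu(\xi)\nu(\xi')H_n$. Since $T\leq n^{1/10}$ and $\gamma=d/4+1/5$, all the errors are $O(n^{-d/4-1/10})$. \qed

\subsection{Step 3: Gluing and proof of Lemma \ref{uniform}}\label{step3}

We may assume that $n$ is large. Let $n_1=\lfloor n/2\rfloor$, $n_2=n-n_1$ and $T=\lfloor n_1^{1/10}\rfloor$. Since $d\geq5$, we have $T^{2-d/2}\lesssim n^{-1/20}$.

\paragraph{Truncating the non-intersection probabilities.} Define $Q^T(x)$ and $Q_*^T$ in the same way as $Q(x)$ and $Q_*$, but with the constraints imposed only for $i,j\leq T$. For a self-avoiding path $\xi$ of length $i$, we have $\nu(\xi)\leq\lim c_{n-i}/c_n=\mu^{-i}$. Hence
\begin{equation}\label{dom}
\nu(\omega(i)=y)\leq a_i(y).
\end{equation}
A union bound and \eqref{loop} give
\begin{equation}\label{QT}
0\leq Q^T(x)-Q(x)\leq\sum_{i+j>T}(a_i*a_j)(x)\lesssim T^{2-d/2}.
\end{equation}
In the same way, $0\leq Q^T_*-Q_*\lesssim T^{2-d/2}$.

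\paragraph{Relaxing the avoidance constraint.} Consider pairs of self-avoiding walks $\omega^1,\omega^2$, of lengths $n_1,n_2$, that start at $0$ and $x$ respectively and end at the same point. Give each pair the weight $\mu^{-n}$. Then $a_n(x)$ is the total weight of the pairs such that
\begin{equation}\label{avoid}
\omega^1(i)\neq\omega^2(j)
\end{equation}
for all $(i,j)\neq(n_1,n_2)$. Let $b_n(x)$ be the total weight of the pairs that satisfy \eqref{avoid} for those $(i,j)\neq(n_1,n_2)$ lying in
$$[0,T]^2\ \cup\ \big([n_1-T,n_1]\times[n_2-T,n_2]\big).$$
A pair counted in $b_n(x)$ but not in $a_n(x)$ has $\omega^1(i)=\omega^2(j)$ for some $(i,j)$ with $T<i+j<n-T$. We cut both walks at this point. For given $(i,j)$, the weight of such pairs is at most
$$(a_i*a_j)(x)\;(a_{n_1-i}*a_{n_2-j})(0).$$
At most $1+\min(t,n-t)$ pairs $(i,j)$ have $i+j=t$. By \eqref{loop},
\begin{equation}\label{relax}
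0\leq b_n(x)-a_n(x)\lesssim\sum_{T<t<n-T}\frac{\min(t,n-t)}{t^{d/2}(n-t)^{d/2}}\lesssim n^{-d/2}\,T^{2-d/2}.
\end{equation}

\paragraph{Evaluating the relaxed count.} The relaxed constraint involves only the ends of the two walks. Identifying each path with its set of vertices, we have
$$b_n(x)=\sum_{\xi_1,\xi_1',\xi_2,\xi_2'}\one_{\xi_1\cap(x+\xi_2)=\emptyset}\;\one_{\xi_1'\cap\xi_2'=\{0\}}\sum_ya_{n_1}^{\xi_1,\xi_1'}(y)\,a_{n_2}^{\xi_2,\xi_2'}(y-x).$$
Lemma~\ref{ends} implies $\sum_{\xi,\xi'}\|a_{n_i}^{\xi,\xi'}\|_2\lesssim n^{-d/4}$. We replace the two factors, one after the other, by their approximations from Lemma~\ref{ends}. By the Cauchy--Schwarz inequality in $y$, the total error is $O(n^{-d/2-1/10})$, uniformly in $x$. With \eqref{semigroup}, this gives
$$b_n(x)=A^2\,Q^T(x)\,Q_*^T\,H_n(x)+O(n^{-d/2-1/10}).$$
Combining this with \eqref{QT} and \eqref{relax} proves the first estimate of Lemma~\ref{uniform}.

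The quantity $p_n$ is the weight of the pairs with $x=0$ that satisfy \eqref{avoid} except at $(0,0)$ and $(n_1,n_2)$. We exempt $(0,0)$ from the relaxed constraint as well. The bound \eqref{relax} is unchanged. The first indicator becomes $\one_{\xi_1\cap\xi_2=\{0\}}$, so that $Q^T(x)$ is replaced by $Q_*^T$. This proves the second estimate. \qed

\section{Closing arguments on Theorem \ref{th1} and proof of Theorem \ref{th2}}\label{closing}

\subsection{Proof of the estimate \eqref{main}}

By \eqref{dom}, a union bound and the decay of $G$ in Theorem~\ref{thA}(iv),
\begin{equation}\label{Qinf}
1-Q(x)\leq(G*G)(x)\lesssim(1+|x|)^{4-d}.
\end{equation}
Sum the first estimate of Lemma~\ref{uniform} over $|x|\leq\sqrt n\log n$. The total error is $O(n^{-1/20}(\log n)^d)$. The sum of $a_n$ tends to $A$, by Lemma~\ref{tail} and Theorem~\ref{thA}(i). The sum of $QH_n$ tends to $1$, by \eqref{Qinf}. Hence $A=A^2Q_*$, that is,
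\begin{equation}\label{Qstar}
Q_*=1/A.
\end{equation}
The left-hand side of \eqref{main} is therefore $O(n^{-d/2-1/20})$. By \eqref{gauss}, it is also $O(n^{-d/2}e^{-c|x|^2/n})$. The geometric mean of these two bounds, with weights $20\eta$ and $1-20\eta$, is \eqref{main}.

\subsection{Proof of Theorem \ref{th2}}

Lemma~\ref{uniform} and \eqref{Qstar} give, for even $n$,
\begin{equation}\label{pn}
p_n=H_n(0)\big(1+O(n^{-1/20})\big).
\end{equation}
Since $p_n=2nq_n\mu^{-n}$ and $H_n(0)=2(d/2\pi Dn)^{d/2}$, this is the formula for $q_n$.

\paragraph{Tightness.} The law of the increments of a uniform closed walk is invariant under cyclic shifts. For $1\leq t\leq n/2$, the estimates \eqref{pn} and \eqref{gauss} give
$$\E|\omega(s+t)-\omega(s)|^4\leq\frac1{p_n}\sum_y|y|^4a_t(y)\,a_{n-t}(y)\lesssim\sum_y|y|^4a_t(y)\lesssim t^2 .$$
For $t>n/2$, the same bound holds by using the complementary arc. Kolmogorov's criterion gives tightness.

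\paragraph{Finite-dimensional distributions.} Fix $0=t_0<t_1<\dots<t_r=1$ with $r\geq2$, and a bounded continuous function $\varphi$ on $(\R^d)^{r-1}$. Constants may now depend on these data. Let $n_i:=\lfloor nt_i\rfloor-\lfloor nt_{i-1}\rfloor$ and $T:=\lfloor(\min_in_i)^{1/10}\rfloor$.

Cut a closed path of length $n$ into $r$ pieces of lengths $n_1,\dots,n_r$. The pieces meet at $r$ junctions, one of which is the origin. Call the path \emph{relaxed} if each piece is self-avoiding and if, at each junction, the $T$ preceding steps and the $T$ following steps meet only at the junction.

A relaxed path that is not a closed self-avoiding walk visits some point at two times whose cyclic distance $t$ satisfies $T<t\leq n/2$. The shorter arc between these times contains a junction, so there are $O(t)$ such pairs of times for each $t$. For each pair, the path splits into two loops of lengths $t$ and $n-t$, each made of at most $r+1$ self-avoiding arcs. By \eqref{loop}, the total weight of these paths is
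$$O\Big(\sum_{t>T}t\cdot t^{-d/2}\,n^{-d/2}\Big)=o(n^{-d/2}).$$

It is thus enough to sum $\mu^{-n}\varphi$, evaluated at the rescaled junction points, over relaxed paths. As in Section~\ref{step3}, we sum over the ends of the $r$ pieces, and we replace the factors $a_{n_i}^{\xi_i,\xi_i'}$ one at a time using Lemma~\ref{ends}. Each replacement is controlled by Young's inequality
$$(|f_1|*\dots*|f_r|)(0)\leq\|f_1\|_2\,\|f_2\|_2\prod_{i\geq3}\|f_i\|_1,$$
where $f_1$ is the difference being estimated. The total error is $O(n^{-d/2-1/10})$. Each piece contributes a factor $A$ and each junction a factor $Q_*^T$. The main term is therefore
$$(AQ_*^T)^r\sum_{y_1,\dots,y_{r-1}}\varphi\Big(\frac{y_1}{\sqrt{Dn/d}},\dots,\frac{y_{r-1}}{\sqrt{Dn/d}}\Big)\prod_{i=1}^rH_{n_i}(y_i-y_{i-1}),\qquad y_0=y_r=0 .$$
By \eqref{Qstar}, $AQ_*^T\to1$. After division by $p_n\sim H_n(0)$, the sum is a Riemann sum for the expectation of $\varphi$ under the Brownian bridge at times $t_1,\dots,t_{r-1}$. The parity factors cancel, because each $y_i$ ranges over half of the lattice. This completes the proof. \qed

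\section{Computations on the factor $Q$}\label{compQ}

Clearly $Q(0)=0$, and the behaviour of $Q$ at infinity is given by \eqref{Qinf}. Two assertions of Theorem~\ref{th1} remain.

\subsection{The value at a neighbour of the origin}

Let $|e|=1$. Deleting the last step of a closed self-avoiding walk gives $p_n=2d\mu^{-1}a_{n-1}(e)$. Comparing \eqref{pn} with \eqref{main}, we get $2d\mu^{-1}AQ(e)=1$. Hence $Q(e)=\mu/(2dA)$.

\subsection{Positivity}

Fix $x\neq0$ and a box $\Lambda=\{-r,\dots,r\}^d$ containing $x$ and $e$. Constants may now depend on $\Lambda$. Since $Q(e)>0$, we have $a_n(e)\geq cn^{-d/2}$ for large odd $n$. By \eqref{gauss}, the walks from $0$ to $e$ that visit $\Lambda$ at some time in $[T,n-T]$ have weight at most
$$\sum_{y\in\Lambda}\ \sum_{T\leq t\leq n-T}a_t(y)\,a_{n-t}(e-y)\lesssim T^{1-d/2}\,n^{-d/2}.$$
Fix $T$ so large that the other walks still have weight at least $cn^{-d/2}$.

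For one of these other walks, let $i<T$ be the last time before $n/2$ at which it is in $\Lambda$, and let $j>n-T$ be the first such time after $n/2$. The box is a $2$-connected graph. By Menger's theorem, it contains two disjoint paths, possibly of length zero, joining $\{0,x\}$ to $\{\omega(i),\omega(j)\}$. Attach them to $\omega[i,j]$, and reverse the result if necessary. We obtain a self-avoiding walk from $0$ to $x$, whose length differs from $n$ by at most $2T+|\Lambda|$.

Up to orientation, $\omega[i,j]$ is the only excursion of the new walk outside $\Lambda$. The number of preimages of the new walk is therefore bounded independently of $n$. It follows that
$$\liminf_{n\to\infty,\ n\text{ odd}}\ n^{d/2}\sum_{|n'-n|\leq2T+|\Lambda|}a_{n'}(x)>0 .$$
By \eqref{main}, this forces $Q(x)>0$. The proof of Theorem~\ref{th1} is complete. \qed

\section{Appendix: Proof of auxiliary results}\label{app}

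\subsection{Proof of Lemma \ref{moments}}

The argument is the usual one; compare \cite[Section 5.4]{MS}. The term $m=1$ is finite. For $m\geq2$, the resummation of connected graphs into laces \cite[Chapter 3]{Sl06} bounds $|J[0,m]|$ by a sum of indicator functions, one for each lace on $[0,m]$. We group the laces by their number $N\geq1$ of edges.

For $N=1$, the indicator forces $\omega(m)=0$ and forces $\omega$ to be self-avoiding on $[1,m]$. The contribution to $\bar J_m(x)$ is at most $\one_{x=0}\,\mu^{-1}\sum_{|e|=1}a_{m-1}(e)$. Theorem~\ref{thA}(iii) shows that its moment of order $\gamma$ in $m$ is finite.

A lace with $N\geq2$ edges corresponds to a division of $[0,m]$ into consecutive intervals of lengths $m_0,\dots,m_{2N-2}$. All these lengths are positive, except possibly the $N-2$ lengths $m_2,m_4,\dots,m_{2N-4}$. The indicator forces $\omega$ to be self-avoiding on each interval. It also forces the displacements $y_i$ over the intervals to satisfy
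$$y_0+y_1=0,\qquad y_{2l-1}+y_{2l}+y_{2l+1}=0\quad(1\leq l\leq N-2),\qquad y_{2N-3}+y_{2N-2}=0 .$$
For even nonnegative functions $f_0,\dots,f_{2N-2}$, the sum of $\prod_if_i(y_i)$ under these constraints equals $\phi_{N-1}(0)$, where
$$\phi_0:=f_0,\qquad\phi_l:=f_{2l}*(f_{2l-1}\,\phi_{l-1}).$$
The inequalities of Young and Cauchy--Schwarz give $\|f*(gh)\|_2\leq\|f\|_2\|g\|_2\|h\|_2$. They also bound $\|f*(gh)\|_\infty$ by the $\ell^\infty$ norm of any one of $f,g,h$ times the $\ell^2$ norms of the other two. By induction, for every index $i_0$,
\begin{equation}\label{chain}
\phi_{N-1}(0)\leq\|f_{i_0}\|_\infty\prod_{i\neq i_0}\|f_i\|_2 .
\end{equation}

Since $m=\sum m_i$ and $x=\sum y_i$, we have
$$m^\gamma+|x|^3\leq(2N)^{\gamma+3}\sum_i\big(m_i^\gamma+|y_i|^3\big).$$
For the term of index $i_0$ in this sum, we apply \eqref{chain} with
$$f_{i_0}(y)=\sum_t(t^\gamma+|y|^3)\,a_t(y).$$
This function is bounded, by Theorem~\ref{thA}(iii) and (iv) and because $d-2\geq3$. For $i\neq i_0$, we take $f_i=G$ if $m_i$ may vanish, and $f_i=G\one_{y\neq0}$ otherwise. Their squared $\ell^2$ norms are $1+B$ and $B$ respectively.

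The laces with $N$ edges thus contribute $O\big(N^{\gamma+4}(B(1+B))^{N/2}\big)$. This is summable in $N$ by Theorem~\ref{thA}(ii). \qed

\subsection{Proof of Lemma \ref{aperiodic}}

Write $\mathsf E,\mathsf N,\mathsf S$ for the steps $e_1,e_2,-e_2$. Following \cite{Kes} and \cite[Section 7.3]{MS}, consider the two paths from $0$ to $3e_1$
$$P=\mathsf{NNNEEESSS},\qquad P'=\mathsf{NNNESENESSS}.$$
They have $9$ and $11$ steps. Both lie in the square $\Sigma=\{0,1,2,3\}^2\times\{0\}^{d-2}$, and both contain its two columns $x_1=0$ and $x_1=3$. Call $v$ a \emph{slot} of a self-avoiding walk $\omega$ if $\omega$ traverses $v+P$ or $v+P'$ in consecutive steps and visits no other point of $v+\Sigma$. Let $Z(\omega)$ be the number of slots.

Distinct slots $v,v'$ have disjoint squares. Indeed, suppose that the squares meet. Then $v'+\Sigma$ contains a point of one of the two outer columns of $v+\Sigma$. This point is visited by $\omega$, so it lies on both patterns, and their time intervals intersect. The later pattern therefore starts strictly inside the earlier one or at its last vertex. The first case is impossible, because the word $\mathsf{NNN}$ can start only at the first letter of $P$ or $P'$. The second is impossible, because $\mathsf S$ cannot be followed by $\mathsf N$.

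Exchanging $P$ and $P'$ at one slot thus gives a self-avoiding walk with the same endpoint, in which all the old slots remain slots. The exchange is an involution, so it creates no new slot. These exchanges partition the self-avoiding walks into classes. Over a class with $Z$ slots whose shortest member has length $\ell$, the sum of $z^{|\omega|}$ is $z^\ell(1+z^2)^Z$, where $|\omega|$ denotes the length.

Take $z=\mu^{-1}e^{-\sigma-i\theta}$ with $\sigma>0$. Grouping the terms of \eqref{resolvent} by classes, we obtain
$$\frac1{|F(\sigma+i\theta,k)|}\leq\sum_\omega|z|^{|\omega|}\,\varrho^{Z(\omega)},\qquad\varrho:=\frac{|1+z^2|}{1+|z|^2}.$$
If $\theta\notin\pi\Z$, then $\varrho\leq\varrho_0<1$ for all small $\sigma$, with $\varrho_0$ depending on $\theta$. Every occurrence of $P$ in the sense of Theorem~\ref{thB} is a slot. The right-hand side is therefore at most $\sum_n(Ce^{-cn}+\bar A\varrho_0^{\alpha n})$, which is finite and independent of $\sigma$. Letting $\sigma\downarrow0$ shows that $F(i\theta,k)\neq0$. \qed

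\end{document}
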